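\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\sq}{\mathsf q}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\err}{\mathrm{err}}
\newcommand{\mse}{\mathrm{mse}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\MMSE}{\mathrm{MMSE}}
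\newcommand{\poly}{\mathrm{poly}}
\allowdisplaybreaks

\title{Optimal estimation of overlapping communities:\\
near-linear time and linear-degree lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how accurately low-degree polynomials can estimate communities in the sparse mixed-membership stochastic block model, and we attain this accuracy in time $O(n\log n)$. Fix the parameters, with positive edge probabilities. For all but countably many average degrees, the best error at any polynomial degree between $\omega(\log n)$ and $o(n)$ is the error of belief propagation on a Galton--Watson tree with a vanishing fraction of revealed labels. This includes the model with $k$ disjoint communities. Below the Kesten--Stigum threshold, constant correlation requires degree $\Omega(n)$, also for planted coloring.

When the number of communities and their overlap grow like a small power of $n$, we obtain correlation linear in the distance $\delta$ to the threshold, in time near-linear in the size of the graph up to a factor $k^3$. Hopkins and Steurer obtained $\delta^{O(1)}$ in time $n^{1/\poly(\delta)}$.

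The lower bounds come from a general simulation: a polynomial of degree $cn$ on a sparse graph with latent labels can be unfolded into an estimator on the tree that is at least as accurate.
\end{abstract}

\tableofcontents

\section{Introduction}

In a stochastic block model every vertex of a random graph carries a hidden label, and the probability of an edge depends on the labels of its endpoints. At constant average degree the labels cannot be recovered exactly, which leaves two questions. How large must the average degree be for an efficient algorithm to beat random guessing? And how small an error can such an algorithm reach?

Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ11} predicted that belief propagation answers both. Their answer to the first question is the Kesten--Stigum threshold. Algorithms reaching it were found for disjoint communities in \cite{Mas14,MNS18,BLM18,AS18}, and for overlapping communities by Hopkins and Steurer \cite{HS17}, who also proposed low-degree polynomials as a model of efficient estimation. We answer the second question in that model and give a fast algorithm with the same error.

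\paragraph{Organization}
The rest of the introduction states the results and compares them with earlier work. Section~\ref{sec:tech} outlines the proofs. Section~\ref{sec:linear} (Linear estimation) gives the algorithm for growing parameters. Section~\ref{sec:bp} (Belief propagation) raises its accuracy to the optimal value. Section~\ref{sec:lower} (Lower bounds) is independent of these two sections. Standard facts are collected in the appendix.

\subsection{Estimating overlapping communities}

\begin{definition}[Mixed-membership block model \cite{ABFX08,HS17}]
Let $k\ge2$, $\alpha\ge0$, $d>0$ and $-\frac k{k-1}\le\epsilon\le k$ with $\epsilon\ne0$. Let $\mu$ be the Dirichlet distribution on the simplex $\Delta_{k-1}$ with all parameters equal to $\alpha/k$. For $\alpha=0$, let $\mu$ be uniform on the coordinate vectors $e_1,\dots,e_k$. Draw $\sigma_1,\dots,\sigma_n$ independently from $\mu$. Then put each pair $ij$ into the graph $G$ independently with probability $\frac dnW(\sigma_i,\sigma_j)$, assumed to be at most $1$, where
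$W(\sigma,\tau)=1+\epsilon(\ip{\sigma,\tau}-\frac1k)$.
\end{definition}

The parameters are known to the algorithm. We write $A$ for the adjacency matrix, $|G|$ for the number of edges, and
\[
K=k(\alpha+1),\qquad \lambda=\frac\epsilon K,\qquad
\beta=\frac1{d\lambda^2},\qquad \delta=1-\beta .
\]
The Kesten--Stigum threshold is $\delta=0$. The normalized label $\phi(\sigma)=\sqrt K(\sigma-\frac1k\one)$ lies in $\HH=\one^\perp\subset\R^k$, and we put $\phi_i=\phi(\sigma_i)$. It has mean zero, covariance the identity $I$ of $\HH$, and norm at most $\sqrt K$ (Fact~\ref{fact:dir}). In these terms $|\lambda|\le1$ and $W(\sigma_i,\sigma_j)=1+\lambda\ip{\phi_i,\phi_j}$.

\paragraph{Measuring the error}
Communities can be identified only up to a permutation matrix $P$. For $\tau_1,\dots,\tau_n\in\Delta_{k-1}$ let
\[
\err(\sigma,\tau)=\min_P\frac1{(k-1)n}\sum_i\|\phi(\tau_i)-P\phi_i\|^2,
\qquad
\corr(\sigma,\tau)=\max_P\frac1n\sum_i\ip{\tau_i,P\sigma_i}-\frac1k .
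\]
The uniform guess has expected error $1$, and the true labels have expected correlation $\frac{k-1}K$. For polynomials one uses a target that is invariant under $P$. Let
\[
\mse(f)=\frac1{k-1}\E\big(f(G)-\ip{\phi_1,\phi_2}\big)^2,
\]
and let $\MMSE_{\le D}$ be the minimum of $\mse(f)$ over polynomials $f$ of degree at most $D$ in the entries of $A$. Again the trivial value is $1$.

\paragraph{Near-linear time}
The main theorem of \cite{HS17} assumes $\delta>0$ and $k,\alpha,\epsilon^2d\le n^{o(1)}$. It achieves expected correlation $\delta^{O(1)}\frac{k-1}K$ in time $n^{1/\poly(\delta)}$, and the authors ask whether near-linear time is possible. Our first result improves the running time, the correlation and the range of parameters.

\begin{theorem}[Linear estimation]\label{thm:linear}
There is a universal constant $\gamma>0$ such that for every $\xi>0$ some randomized algorithm has the following guarantee. If $K\le n^\gamma$, $\delta>0$ and $n\ge n_0(\xi)$, it uses $O_\xi(k^3(n+|G|)\log n)$ arithmetic operations and outputs $\tau_1,\dots,\tau_n\in\Delta_{k-1}$ with
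\[
\E\,\err(\sigma,\tau)\le1-\delta+\xi,\qquad
\E\,\corr(\sigma,\tau)\ge\big(1-\sqrt{1-\delta+\xi}\,\big)\frac{k-1}K\ge\frac{\delta-\xi}2\cdot\frac{k-1}K .
\]
\end{theorem}

\paragraph{Main result}
For constant parameters we can identify the optimal error. It is expressed through the local limit of the graph.

\begin{definition}[Tree with revealed labels]
In the random tree $\cT(d,\eta)$ the root $o$ has a label drawn from $\mu$. The labels of the children of a node with label $\sigma$ form a Poisson process of intensity $d\,W(\sigma,\tau)\mu(d\tau)$. Each label is revealed independently with probability $\eta$. The observer sees the tree and the revealed labels. Put
\[
q(d,\eta)=\frac1{k-1}\E\big\|\E[\phi_o\mid\text{observation}]\big\|^2,
\qquad \sq(d)=\lim_{\eta\downarrow0}q(d+\eta,\eta).
\]
\end{definition}

The posterior mean on a tree is what belief propagation computes. The function $q$ is nondecreasing in both arguments, because the observer can discard subtrees or labels at random. So $\sq$ is well defined and nondecreasing, and its left limit $\sq(d^-)$ equals $\sq(d)$ for all but countably many $d$. Lemma~\ref{lem:ks} shows that $\sq(d)=0$ if $\delta<0$ and that $\sq(d)\ge\delta$ if $\delta>0$.

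\begin{theorem}[Optimal estimation]\label{thm:main}
Let $d,\epsilon,k,\alpha$ be constants with $-\frac k{k-1}<\epsilon<k$, and let $\xi>0$. There are constants $c,C>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(a)] A randomized algorithm with expected running time $O(n\log n)$ outputs $\tau_1,\dots,\tau_n\in\Delta_{k-1}$ with
\[
\E\,\err(\sigma,\tau)\le1-\sq(d^-)+\xi,\qquad
\mse\big(\ip{\phi(\tau_1),\phi(\tau_2)}\big)\le1-\sq(d^-)^2+\xi .
\]
\item[(b)] $\MMSE_{\le C\log n}\le1-\sq(d^-)^2+\xi$.
\item[(c)] $\MMSE_{\le cn}\ge1-\sq(d)^2-\xi$. This part also holds at the two extreme values of $\epsilon$.
\end{enumerate}
In particular, for all but countably many $d$ we have $\MMSE_{\le D}\to1-\sq(d)^2$ whenever $\omega(\log n)\le D\le o(n)$, and the algorithm comes within $\xi$ of this limit.
\end{theorem}

To our knowledge the theorem is new even for disjoint communities, $\alpha=0$.

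\paragraph{Comparison to previous algorithms}
For a constant number of disjoint communities, Abbe and Sandon \cite{AS18} achieve nontrivial correlation above the threshold in time $O(n\log n)$. Chin, Mossel, Sohn and Wein \cite{CMSW25} do so in polynomial time for a growing number of disjoint communities. Stephan and Massouli\'e \cite{SM20} analyze the non-backtracking spectrum for general low-rank models. In our model the informative eigenvalue has multiplicity $k-1$, so the eigenspace alone does not identify the communities.

Optimal accuracy is known for two disjoint communities \cite{MNS16,YP22}, and for more communities sufficiently far above the threshold \cite{CS20,GP23}. For instance, Gu and Polyanskiy \cite{GP23} treat $d\lambda^2>1+C\max\{\lambda,1/k\}\log k$, given a suitable initial estimator. These works prove optimality among all estimators, by showing that belief propagation forgets its initialization. Our notion of optimality is weaker, and in return we need no uniqueness or stability of fixed points.

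\subsection{Lower bounds at linear degree}

Part (c) is a special case of a comparison that holds for arbitrary labels and kernels. The graph and the tree are defined from $\mu$ and $W$ as above.

\begin{theorem}[Unfolding]\label{thm:unfold}
Let $\mu$ be any probability distribution, and let $W\ge0$ be a symmetric measurable kernel with $dW\le\Lambda$, where $\Lambda\ge1$. Let $m\ge1$ and $0<\nu,\eta\le1$, and suppose that
\begin{equation}\label{eq:degree}
D+m\le10^{-5}\Big(\frac{\nu\eta}\Lambda\Big)^2n .
\end{equation}
For every polynomial $f(G)$ of degree at most $D$ there is a randomized estimator $F$, observing $m$ independent copies of $\cT((1+\nu)d,\eta)$, such that
\[
\E(F-x)^2\le\E(f-x)^2
\]
for every square-integrable function $x$ of $m$ labels. On the left $x$ is evaluated at the roots, and on the right at the vertices $1,\dots,m$.
\end{theorem}

\begin{corollary}[Below the threshold]\label{cor:ks}
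Let $d,\epsilon,k,\alpha$ be constants with $d\lambda^2<1$. There is a constant $C$ such that $\MMSE_{\le D}\ge1-C(D+1)/n$ for all $D$.
\end{corollary}

Hopkins and Steurer asked whether the degree needed below the threshold is linear, or even quadratic, in $n$. With the variance measured under the block model, the corollary shows that it is at least linear. On the other hand, degree $O(n)$ already approximates the Bayes estimator (Remark~\ref{rem:linear}).

\paragraph{Comparison to previous lower bounds}
For disjoint communities below the threshold, Sohn and Wein \cite{SW25} rule out degree $n^c$ for a small constant $c$. This was extended to $k\le n^{1/2-\Omega(1)}$ in \cite{CMSW25}, under a hypothesis that excludes planted coloring. Corollary~\ref{cor:ks} is restricted to constant $k$, but it reaches linear degree and includes planted coloring ($\alpha=0$, $\epsilon=-\frac k{k-1}$). The lower bounds of \cite{DHSS25,Li26} concern running time and are conditional on a low-degree conjecture. None of these bounds determines the error above the threshold.

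The closest earlier results are for the Gaussian spiked Wigner model. Montanari and Wein \cite{MW22} showed that approximate message passing is optimal among polynomials of constant degree. Fu, Jones, Sohn and Wein \cite{FJSW26} recently extended this to degree $o(n)$ when the fixed point is stable, by constructing a dual certificate in the framework of \cite{SW25}. They also gave matching polynomials of degree $O(\log n)$. Parts (b) and (c) of Theorem~\ref{thm:main} are the counterpart of their theorem for sparse graphs, where messages are not Gaussian and the fixed point is a distribution rather than a number.

\paragraph{What remains open}
Our lower bounds concern polynomials. They do not prove the conjecture of \cite{HS17} about all polynomial-time algorithms. The bounds in Theorem~\ref{thm:main} do not match at a jump of $\sq$. For growing parameters, and for the two extreme values of $\epsilon$, the only upper bound we prove is Theorem~\ref{thm:linear}.

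\section{Techniques}\label{sec:tech}

\paragraph{Locally colorful walks}
The estimator of \cite{HS17} is built from self-avoiding walks of length $\Theta(\log n)$. It is evaluated by color coding \cite{AYZ95}, which causes the large exponent in the running time. Like Abbe and Sandon \cite{AS18}, we forbid only short cycles. We enforce this with a constant number of colors, so the resulting matrix $M$ can be applied to a vector quickly.

Applying $M$ to random vectors gives a noisy image of the labels under an unknown linear map. We learn this map from second and third moments on held-out vertices, following the method of moments \cite{AGHK14,LRA93}. This is a problem in dimension $k$ with nearly $n$ samples, so no robust tensor decomposition is needed. A second application of $M$ removes most of the noise.

\paragraph{Weak hints}
A coloring correlated with the labels turns each held-out edge into a weak hint about its endpoint. We then run belief propagation on the other edges, as in the two-stage scheme of \cite{MNS16}. The new point is that hints of any fixed strength are worth at least as much as a sufficiently small fraction of revealed labels. This is a comparison of channels in the ``less noisy'' order (see \cite{MP18}), and it makes the algorithm meet the lower bound.

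\paragraph{Unfolding a polynomial}
A monomial is a subgraph $H$ of the complete graph. On a tree we can imitate it by choosing a subforest $T\subseteq H$, counting its copies, and using revealed labels to account for the other edges. Every choice of $T$ gives the right mean, but a single choice can have enormous variance. We use a signed combination of all choices. The signs cancel every contribution to the variance except those that come from cycles of $H$, or from paths between the roots. A cycle gains a factor of about $D/n$, which pays for the revealed labels that it uses. The slightly larger degree of the tree pays for the number of ways to open the cycles.

\section{Linear estimation for mixed-membership block models}\label{sec:linear}

\subsection{Main algorithm}

In this section $K=O(n^\gamma)$ and $\delta\ge\xi$. Constants in exponents $O(\gamma)$ are universal, and other constants may depend on $\xi$. A number, vector or tensor is \emph{moderate} if its norm is at most $n^{O(\gamma)}$, and \emph{tiny} if its norm is at most $n^{-1/2+O(\gamma)}$. For random quantities these bounds must hold with probability $1-O(n^{-2\gamma})$. By Markov's inequality it suffices to bound the root mean square. We combine only boundedly many such bounds, and $\gamma$ is a sufficiently small constant.

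Put $a_{ij}=(A_{ij}-d/n)/(d\lambda)$ for $i\ne j$, and $a_{ii}=0$. Since $d|\lambda|\ge1$ we have $|a_{ij}|\le1$. For $i\ne j$ and $m\ge2$,
\begin{equation}\label{eq:edge}
\E[a_{ij}\mid\sigma]=\frac{\ip{\phi_i,\phi_j}}n,\qquad
\big|\E[a_{ij}^m\mid\sigma]\big|\le\E[a_{ij}^2\mid\sigma]=\frac\beta nV(\sigma_i,\sigma_j).
\end{equation}
Here $V=1-\frac dn+(1-\frac{2d}n)(W-1)$. It lies in $[0,2K]$, and its average over either argument is at most $1$.

\begin{definition}[Walk matrix]
Let $\ell=\lceil2\xi^{-1}\ln n\rceil$, so that $\beta^\ell\le n^{-2}$. Choose a constant $r\ge2$ with $2^{\ell/r}\le n^\gamma$. Then choose a constant $b$ with
\[
(1-r/b)^\ell\ge n^{-\gamma}\qquad\text{and}\qquad\sum_{j\ge0}\Big(\frac\beta{1-r/b}\Big)^j\le\frac1\delta+\xi .
\]
Color the vertices uniformly at random with $b$ colors. A walk in the complete graph is \emph{admissible} if any $r+1$ consecutive vertices have distinct colors. A path of length $j$ is admissible with probability $\pi_j=\prod_{i=1}^j(1-\min(i,r)/b)$. Let
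\[
M_{ij}=\frac1{\pi_\ell}\sum_{\substack{w_0=i,\,w_1,\dots,w_\ell=j\\\text{admissible}}}\ \prod_{t=1}^\ell a_{w_{t-1}w_t}.
\]
\end{definition}

We state the three lemmas behind the algorithm and prove them in Section~\ref{sec:linproofs}. Let $\Phi$ be the matrix with rows $\phi_i$.

\begin{lemma}[Walk moments]\label{lem:walk}
The matrix $M$ can be applied to a vector in time $O((n+|G|)\log n)$, and
\begin{enumerate}
\item[(i)] $\E\|M\|_F^2\le n^{O(\gamma)}$;
\item[(ii)] $\E\|\frac1n\Phi^\top M\Phi-I\|_F^2\le n^{-1+O(\gamma)}$;
\item[(iii)] $\E\frac1n\|M\Phi\|_F^2\le(k-1)(\frac1\delta+\xi)+o(1)$.
\end{enumerate}
\end{lemma}

A \emph{family} $X$ on a vertex set $S$ consists of vectors $X_j\in\HH$ for $j\in S$, which we also view as the rows of a matrix. Put
\[
|X|^2=\frac1{|S|}\sum_{j\in S}\|X_j\|^2,\qquad R(X)=\frac1{|S|}\sum_{j\in S}X_j\phi_j^\top .
\]
The \emph{transfer} of $X$ to a set $S'$ disjoint from $S$ is the family $Y_v=\frac n{|S|}\sum_{j\in S}a_{vj}X_j$, $v\in S'$. All vertex sets below have size $\Omega(n/\log n)$.

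\begin{lemma}[Transfer]\label{lem:transfer}
Condition on $X$ and on the labels in $S$. Suppose that $|X|$ is moderate and that, given all labels, the edges between $S$ and $S'$ still have their original law. Then, given all labels, the $Y_v$ are independent, with means $R(X)\phi_v$ and uniformly moderate variances. If the labels in $S'$ also have their original law, then $|Y|$ is moderate and $R(Y)-R(X)$ is tiny.
\end{lemma}

\begin{lemma}[Calibration]\label{lem:calib}
Let $X$ be a family on $S$ with $|X|$ and $R(X)^{-1}$ moderate. Let $B_1,\dots,B_4$ be further disjoint sets, none of whose edges were used to compute $X$. In time $O(k^3(n+|G|))$, and without using edges between $S$ and $B_4$, one can compute an operator $\hat R$ on $\HH$ such that $\hat R^{-1}R(X)-P$ is tiny for some permutation matrix $P$.
\end{lemma}

\begin{algorithm}[Linear estimation]\label{alg:linear}\leavevmode
\begin{enumerate}
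\item Set aside random disjoint sets $B_1,\dots,B_4$ of size $\lceil n/\log n\rceil$. Let $S$ be the remaining vertices, and let $M$ be the walk matrix of the block model $G[S]$.
\item Compute $X=\sqrt{|S|}\,Mg$, where the rows of $g$ are independent standard Gaussians in $\HH$.
\item Compute $\hat R$ by Lemma~\ref{lem:calib}.
\item Transfer the family $(\hat R^{-1}X_j)_j$ from $S$ to $B_1$, then to $B_4$, and then back to $S$. Call the result $Z$, and let $\hat\Phi=MZ$.
\item For $i\in S$, output the $\tau_i\in\Delta_{k-1}$ for which $\phi(\tau_i)$ is closest to $\delta\hat\Phi_i$. For $i\notin S$, output the uniform vector.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
If $\delta<\xi$ the uniform guess suffices. Otherwise we run Algorithm~\ref{alg:linear} and prove the error bound with $O(\xi)$ in place of $\xi$. The graph $G[S]$ is a block model with average degree $d|S|/n$, so passing to it changes $\delta$ by $o(1)$. Below, $\Phi$ has rows indexed by $S$.

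By Lemma~\ref{lem:walk}(i), $|X|$ is moderate. Given $M$ and the labels, the rows of $R(X)$ are independent Gaussians with covariance $\Phi^\top MM^\top\Phi/|S|$. By Lemma~\ref{lem:walk}(ii) and Chebyshev's inequality, with probability $1-O(n^{-2\gamma})$ every unit vector $u\in\HH$ satisfies
\[
\|M^\top\Phi u\|\cdot\|\Phi u\|\ge u^\top\Phi^\top M\Phi u\ge|S|/2,\qquad\|\Phi u\|^2\le2|S| .
\]
So this covariance is at least $I/8$. A square standard Gaussian matrix of order $k-1$ has a moderate inverse, since the distance of each row from the span of the others is the absolute value of a standard Gaussian. Hence $R(X)^{-1}$ is moderate and Lemma~\ref{lem:calib} applies.

The transfers of $X$ commute with multiplication by $\hat R^{-1}$. By Lemma~\ref{lem:transfer}, the family obtained on $B_4$ therefore has moderate norm, and its matrix $R'$ differs from a permutation matrix $P$ by a tiny amount. The last transfer uses only edges between $B_4$ and $S$. Conditioned on everything else, $Z=\Phi R'^\top+N$, where the rows of $N$ are independent and centered with moderate variances. Thus $\E|MN|^2\le n^{-1+O(\gamma)}\|M\|_F^2$. Together with Lemma~\ref{lem:walk}(i) and (iii), this shows that
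\begin{equation}\label{eq:phihat}
|\hat\Phi-M\Phi P^\top|\ \text{ is tiny.}
\end{equation}
By Lemma~\ref{lem:walk}(ii) and (iii),
\[
\E|\delta M\Phi-\Phi|^2\le(k-1)\big(\delta^2(\tfrac1\delta+\xi)-2\delta+1+o(1)\big)\le(k-1)(1-\delta+2\xi).
\]
Projection onto the convex set $\phi(\Delta_{k-1})$ does not increase the error. The failure event contributes $O(Kn^{-2\gamma})=o(1)$, and the vertices outside $S$ contribute $o(1)$. This proves the bound on $\err$.

For the correlation, let $P$ attain the minimum in $\err$. Write $\ip{\phi(\tau_i),P\phi_i}=\|\phi_i\|^2-\ip{P\phi_i-\phi(\tau_i),P\phi_i}$, average, and apply Cauchy--Schwarz. This gives $K\,\E\,\corr\ge(k-1)(1-\sqrt{\E\,\err})$.
\end{proof}

\subsection{Proofs of lemmas}\label{sec:linproofs}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
To apply $M$, build the walks one step at a time and keep one vector for each sequence of $r$ most recent colors. Each of the $\ell$ steps takes $O(1)$ multiplications by $(a_{ij})$, which is a sparse matrix plus a matrix of rank one.

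\emph{A general bound.}
The moments we need are sums over $p\in\{1,2\}$ walks. Each term is the expectation of the weights of the walks times a function of the labels of their endpoints, and this function is bounded by $K^2$. The walks have no repeated vertex within $r+1$ consecutive positions. Let $U$ be their union, with $v$ vertices and $e$ edges, and let $s=e-v+p\ge0$. We claim that the terms with a given $s$ have total absolute value at most
\begin{equation}\label{eq:excess}
n^{p-s+O(\gamma)(s+1)} .
\end{equation}

Only endpoints of the walks can be leaves of $U$, so $\sum_{x:\deg x\ge3}(\deg x-2)\le2s$. Call a vertex special if it is an endpoint or has degree at least $3$. There are at most $2s+2p$ special vertices, and they cut $U$ into at most $3s+p$ segments. Since the walks do not backtrack, all edges of a segment are used equally often. Integrate out the interior labels of a segment of length $j$ using \eqref{eq:edge}. A segment used once gives $n^{-j}$ times the inner product of its end labels, hence at most $Kn^{-j}$. A segment used more often gives at most $2K(\beta/n)^j$. The colors contribute at most $\pi_\ell^{-2}\le n^{2\gamma}$. So each term is at most $n^{-e+O(\gamma)(s+1)}$, with a further factor $\beta$ for every edge used more than once.

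Up to isomorphism there are $\ell^{O(s+1)}$ choices for $U$ together with the starting vertices, and each can be placed in at most $n^v$ ways. A path in $U$ of given length and starting vertex is determined by its first edge and by a choice among $\deg x-1$ exits at each later vertex $x$. So there are at most $2\prod_x\max(1,\deg x-1)\le2^{2s+1}$ such paths. Each walk is a concatenation of $\lceil\ell/r\rceil$ paths, so there are $n^{O(\gamma)(s+1)}$ choices for the walks in $U$. This proves \eqref{eq:excess}.

\emph{Part (i).}
The two walks share both endpoints, so $s\ge1$. If $s=1$ then $U$ is a tree and both walks are the same path. These terms carry an extra factor $\beta^\ell\le n^{-2}$. The terms with $s\ge2$ sum to $n^{O(\gamma)}$.

\emph{Part (ii).}
Let $Q=\frac1n\Phi^\top M\Phi$. In $\E\operatorname{tr}Q$ we have $p=1$, and the terms with $s=0$ are the paths. They contribute $(k-1)(1-O(\ell^2/n))$. In $\E\|Q\|_F^2$ we have $p=2$, and the terms with $s=0$ are the pairs of disjoint paths. They contribute at most $k-1$. In both cases the other terms contribute $n^{-1+O(\gamma)}$. Now expand $\|Q-I\|_F^2$.

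\emph{Part (iii).}
The walks share their starting vertex, so $s\ge1$, and the terms with $s\ge2$ contribute $n^{O(\gamma)}$ to $\E\|M\Phi\|_F^2$. If $s=1$, the walks are paths that share their first $j$ edges and are disjoint afterwards. There are at most $n^{2\ell-j+1}$ such pairs, and both paths are admissible with probability $\pi_\ell^2/\pi_j$. If $u$ is the last common vertex, the two branches integrate to $n^{-2(\ell-j)}\|\phi_u\|^2$. The common part, integrated from its start, gives at most $(\beta/n)^j$. So these terms sum to at most $n(k-1)\sum_j\beta^j/\pi_j\le n(k-1)(\frac1\delta+\xi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
By \eqref{eq:edge}, the vector $Y_v$ has mean $R(X)\phi_v$ and variance at most $2K\frac n{|S|}|X|^2$. Different $v$ use different edges. If the labels in $S'$ are independent samples from $\mu$, then $R(Y)$ is an average of $|S'|$ independent terms with mean $R(X)$ and moderate second moment.
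\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:calib}]
Let $R=R(X)$. For $i=1,2,3$, transfer $X$ to $B_i$ and then to $B_4$, obtaining $Y^i$. Condition on the labels and edges outside $B_4$. The triples $(Y^1_v,Y^2_v,Y^3_v)$ are then independent and identically distributed. Given $\phi_v$, the three entries are independent, with moderate variances and means $R_i\phi_v$, where $R_i-R$ is tiny. So the averages of $Y_v^1\otimes Y_v^2$ and $Y_v^1\otimes Y_v^2\otimes Y_v^3$ estimate $\Sigma=RR^\top$ and $\E(R\phi)^{\otimes3}$ with tiny error.

The operator $O=\Sigma^{-1/2}R$ is orthogonal on $\HH$. Extend it to $\R^k$ by $O\one=\one$, and let $\tilde e_s=e_s-\frac1k\one$. By Fact~\ref{fact:dir},
\[
\frac{\alpha+2}{2\sqrt K}\,\E(\Sigma^{-1/2}R\phi)^{\otimes3}+\sum_s\big(e_s^{\otimes3}-\tilde e_s^{\otimes3}\big)=\sum_s(Oe_s)^{\otimes3}.
\]
Here we used that the second sum on the left is built from $I$ and $\one$ alone, and so is fixed by $O^{\otimes3}$. As $\Sigma$ and $\Sigma^{-1}$ are moderate, we can estimate $\Sigma^{\pm1/2}$ and this tensor with tiny error.

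Contract the tensor with a standard Gaussian vector. The resulting matrix has eigenvectors $Oe_s$, and its eigenvalues are independent standard Gaussians. All gaps between them exceed $n^{-4\gamma}$ with probability $1-O(n^{-2\gamma})$. By the Davis--Kahan theorem, diagonalizing the symmetrized estimate yields the vectors $\pm Oe_s$, in some order and with tiny error. The identity $\ip{Oe_s,\one}=1$ fixes the signs. We thus know $OP^\top$ with tiny error for some permutation matrix $P$. Let $\hat R$ be the resulting estimate of $\Sigma^{1/2}OP^\top=RP^\top$ on $\HH$.
\end{proof}

\section{Belief propagation from weak hints}\label{sec:bp}

In this section the parameters are constants and $W\ge w_0>0$. We prove parts (a) and (b) of Theorem~\ref{thm:main}. If $d\lambda^2\le1$, then $\sq(d^-)=0$ by Lemma~\ref{lem:ks} and there is nothing to prove. Otherwise fix $d_0<d_1<d$ with $d_0\lambda^2>1$ and $\sq(d_0)\ge\sq(d^-)-\xi$, and let $d_2=d-d_1$. Put each edge of $G$ into $G_1$ with probability $d_1/d$, and into $G_2$ otherwise. It suffices to prove the bounds with $O(\xi)$ in place of $\xi$.

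\subsection{Main algorithm}

Let $0<|\theta|\le1/(2\sqrt K)$. The \emph{hint tree} is the tree $\cT(d_1,0)$ in which each node $v$ also receives a Poisson number of \emph{hints}, with mean $d_2$. The hints are independent colors in $[k]$, equal to $s$ with probability $\frac1k(1+\theta\phi_v(s))$. Let $m^{(t)}$ be the posterior mean of $\phi_o$ given the nodes up to depth $t$ and their hints. By symmetry, $\E\,m^{(t)}m^{(t)\top}=h_tI$ for a number $h_t$, which is nondecreasing in $t$.

\begin{lemma}[Hints replace revealed labels]\label{lem:hints}
For every such $\theta$ we have $\lim_th_t\ge\sq(d_0)$.
\end{lemma}

\begin{lemma}[Initial coloring]\label{lem:color}
There are a constant $\theta$ as above and an algorithm with running time $O((n+|G_1|)\log n)$ which, given $G_1$, partitions $[n]$ into color classes $V_1,\dots,V_k$ as follows. With probability at least $1-\xi-o(1)$, there is a permutation matrix $P$ such that, uniformly in $s\in[k]$ and $\tau\in\Delta_{k-1}$,
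\[
\frac1n\sum_{j\in V_s}W(\tau,\sigma_j)=\frac1k\big(1+\theta\ip{e_s,P\phi(\tau)}\big)+o(1).
\]
\end{lemma}

With this $\theta$, choose $t$ such that $h_t\ge\sq(d^-)-2\xi$. Let $m'$ equal $m^{(t)}$ if the observation has at most $N$ nodes and hints, and $0$ otherwise. Then $\E\,m'\phi_o^\top=\E\,m'm'^\top=h'I$, and we choose the constant $N$ so that $h'\ge\sq(d^-)-3\xi$. The function $m'$ is given by a finite table.

\begin{algorithm}[Optimal estimation]\leavevmode
\begin{enumerate}
\item Rename the vertices at random, and color them by Lemma~\ref{lem:color}.
\item Give each vertex the colors of its neighbors in $G_2$ as hints.
\item For each vertex $i$, evaluate $m'$ on the ball of radius $t$ around $i$ in $G_1$, with its hints. Use $0$ if the ball is not a tree. Output the $\tau_i$ for which $\phi(\tau_i)$ is this value.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
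Each exploration can be stopped after $N$ steps, so step 3 takes time $O(n)$.

Condition on the labels, on $G_1$ and on a successful coloring. Each pair outside $G_1$ belongs to $G_2$ independently, with probability $(1+o(1))\frac{d_2}nW(\sigma_i,\sigma_j)$. By Poisson approximation, the hints at any bounded set of vertices of bounded degree in $G_1$ are within $o(1)$ in total variation of independent hints for the labels $P\sigma$.

Breadth-first exploration shows that the labeled balls around two given vertices of $G_1$ converge in total variation to two independent copies of the tree. So by Chebyshev's inequality, the average over the vertices of any bounded function of the labeled ball converges in probability to its mean on the tree. This holds simultaneously for all $k!$ relabelings $P$. A second application of Chebyshev's inequality, over the hints, now shows that on the event of success
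\[
\frac1n\sum_i\phi(\tau_i)(P\phi_i)^\top\to h'I,\qquad\frac1n\sum_i\phi(\tau_i)\phi(\tau_i)^\top\to h'I
\]
in probability. Also $\frac1n\sum_i\phi_i\phi_i^\top\to I$. Expanding the squares gives $\err(\sigma,\tau)\le1-h'+o(1)$ and
\[
\frac1{n^2}\sum_{i,j}\big(\ip{\phi(\tau_i),\phi(\tau_j)}-\ip{\phi_i,\phi_j}\big)^2\to(k-1)(1-h'^2).
\]
The errors are bounded, so failure costs $O(\xi)$. The algorithm treats all vertices alike, so the last average determines the error for the pair $1,2$.
\end{proof}

\subsection{Proofs of lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:hints}]
In $\cT(d_1,\eta)$, the subtree below a revealed node gives no further information about the root. Hence $q(d_1,\eta)\le\eta+q^*$. Here $q^*$ is the accuracy on the tree $\cT(d_1,0)$ in which every node $u$ also receives revealed leaves, whose labels form a Poisson process of intensity $\eta d_1W(\sigma_u,\tau)\mu(d\tau)$. We show that $q^*\le\lim_th_t$ for all small $\eta$. Since $q(d_1,\eta)\ge\sq(d_0)$ for $\eta\le d_1-d_0$, the lemma follows by letting $\eta\to0$.

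By martingale convergence we may cut the tree at a finite depth. We condition on its shape, which is independent of the labels. For an observation $\mathcal O$, let $\Psi(\mathcal O)=\E\|\E[\phi_o\mid\mathcal O]\|^2$. Suppose that we observe one more point $z$, whose conditional density given the labels is $r_z(\sigma_u)$ with respect to some probability measure. By Bayes' rule, $\Psi$ increases by
\[
\E\int\frac{\|\operatorname{Cov}(\phi_o,r_z\mid\mathcal O)\|^2}{\E[r_z\mid\mathcal O]}\,dz .
\]
Let $c=\E\|\operatorname{Cov}(\phi_o,\phi_u\mid\mathcal O)\|_F^2$. A revealed leaf at $u$ has $r_\tau=1+\lambda\ip{\phi_u,\phi(\tau)}\ge w_0$ with respect to $\mu$, so it gains at most $\lambda^2c/w_0$. A hint at $u$ has $r_s=1+\theta\phi_u(s)\le2$ with respect to the uniform measure, so it gains at least $\theta^2c/(2k)$. Take $\eta$ so small that $\eta d_1\lambda^2/w_0\le d_2\theta^2/(2k)$.

Split each of the two Poisson processes at $u$ into $j$ independent equal parts. The number of points in a part is independent of the labels, and it exceeds $1$ with probability $O(j^{-2})$. So whatever else is observed, replacing one part of the leaves by one part of the hints decreases $\Psi$ by at most $O(j^{-2})$. Replace all $j$ parts and let $j\to\infty$. Doing this at every node proves the claim.
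\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
Set aside four sets of size $\lceil n/\log n\rceil$ and run steps 1--4 of Algorithm~\ref{alg:linear} on the rest of $G_1$. By \eqref{eq:phihat} and Lemma~\ref{lem:walk}, there is a constant $C\ge1$ such that, with probability $1-\xi-o(1)$, we have $|\hat\Phi|^2\le C$ and $R(\hat\Phi)$ is within $o(1)$ of a permutation matrix.

Let $L=4C\sqrt K$, and obtain $X$ from $\hat\Phi$ by replacing all rows longer than $L$ by zero. This changes $R$ by at most $\sqrt KC/L=\frac14$ in operator norm. Apply Lemma~\ref{lem:calib} to $X$ with the four reserved sets. Let $X'_j=\hat R^{-1}(X_j-\bar X)$, where $\bar X$ is the average of $X$. With high probability $\|\hat R^{-1}\|\le2$, so $\|X'_j\|\le4L$. Moreover $\sum_jX'_j=0$ and $R(X')=P+o(1)$ for a permutation matrix $P$.

Give $j\in S$ the color $s$ with probability $\frac1k(1+X'_j(s)/(4L))$, and color the other $o(n)$ vertices arbitrarily. With high probability,
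\[
\frac{|V_s|}n=\frac1k+o(1),\qquad\frac1n\sum_{j\in V_s}\phi_j=\frac{P^\top\tilde e_s}{4Lk}+o(1).
\]
This is the claim with $\theta=\lambda/(4L)$.
\end{proof}

\subsection{Low-degree estimate with the same error}

We approximate the posterior mean on the hint tree by a polynomial, and imitate its hints by long paths. The paths end in stars, which extend the long-armed stars of \cite{HS17}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\beta_1=1/(d_1\lambda^2)<1$. Choose $0<\theta\le1/(2\sqrt K)$ with $\frac k{2\theta^2}\ge\frac K{\lambda^2(1-\beta_1)}$. By Lemma~\ref{lem:hints}, choose $t$ with $h_t\ge\sq(d^-)-2\xi$. Put $x=\ip{\phi_1,\phi_2}$. On two independent hint trees with roots $1$ and $2$, the estimator $F^*=\ip{m_1^{(t)},m_2^{(t)}}$ satisfies $\E(F^*-x)^2=(k-1)(1-h_t^2)$.

\emph{A polynomial on the trees.}
Regard each hint as an extra leaf, and give a hint of color $s$ the vector $Y=k\tilde e_s/\theta$. For a hint at $v$,
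\[
\E[Y\mid\sigma_v]=\phi_v,\qquad\E[YY^\top\mid\sigma_v]\succeq\frac k{2\theta^2}I .
\]
A \emph{pattern} consists of a finite forest $T$ with two roots, some of whose leaves are hints, together with a set $H$ of its hints and a partition $\cP$ of $H$. Its \emph{count} is
\[
\sum_\iota\Big\langle\bigotimes_{B\in\cP}\E\phi^{\otimes B},\ \bigotimes_{h\in H}Y_{\iota(h)}\Big\rangle,
\]
summed over the embeddings $\iota$ of $T$ into the two hint trees.

The size of a Poisson tree of finite depth has all exponential moments, by induction on the depth. So by Fact~\ref{fact:mobius}, $F^*$ is an $L^2$ limit of sums of functions of subforests of bounded size. These functions are invariant under permuting the colors. Each is multilinear in the vectors $(1,Y)$ of its hints, with invariant coefficient tensors, because the $k$ possible values of $(1,Y)$ form a basis. By Fact~\ref{fact:dir}, some finite linear combination $F$ of pattern counts therefore satisfies $\E(F-x)^2\le\E(F^*-x)^2+\xi$.

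\emph{A polynomial on the graph.}
Extend each pattern to a graph $J$. Add one new vertex for each block of $\cP$, and join it to every hint in the block by an \emph{arm}, a new path of length $\ell=\lceil C_1\log n\rceil$. Replace the count of the pattern by
\[
\lambda^{-|H|}n^{|H|-|\cP|}\sum_{\iota}\ \prod_{e\text{ ordinary}}A^{(1)}_{\iota(e)}\prod_{e\text{ to a hint}}A^{(2)}_{\iota(e)}\prod_{e\text{ in an arm}}a^{(1)}_{\iota(e)} .
\]
Here $\iota$ ranges over injective maps $V(J)\to[n]$ fixing the roots, $A^{(i)}$ is the adjacency matrix of $G_i$, and $a^{(1)}=(A^{(1)}-d_1/n)/(d_1\lambda)$. Call the resulting linear combination $f$. The power of $n$ is the number of edges of $J$ minus its number of non-root vertices. By \eqref{eq:edge}, a hint at $v$ and its arm, ending at $z$, integrate to $\lambda\ip{\phi_v,\phi_z}$ times the edge densities. So Fact~\ref{fact:mecke} gives $\E[xf]\to\E[xF]$.

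\emph{Overlaps.}
Expand $\E f^2$ over pairs of embeddings of graphs $J,J'$. Group the pairs by their \emph{overlap}, the set of identifications between vertices of $J$ and $J'$. Let $O$ consist of the shared vertices and of the edges that both embeddings take from the same $G_i$. Suppose that $O$ has $c$ components, $e$ edges and $v$ non-root vertices. All but boundedly many components are subpaths of arms. Hence there are $\ell^{O(c)}$ overlaps with $c$ components, and $e-v\le C_0-c$ for a constant $C_0$ depending only on the patterns.

The union of the embeddings splits into $O(c)$ segments, which we integrate as in the proof of Lemma~\ref{lem:walk}. A pair used once in $G_1$ and once in $G_2$ gives $O(n^{-2})$, like two separate edges. So one overlap contributes at most $O(1)^c\beta_1^en^{e-v}$.

Choose $C_1$ so that $\beta_1^\ell\le n^{-C_0}$. Then the overlaps in which $O$ contains a whole arm contribute $o(1)$. Otherwise $O$ is a forest with the roots in different components, because every cycle of $J$ and every path between its roots contains an arm. Then $e-v=2-c$, so the overlaps with $c>2$ also contribute $o(1)$. If $c=2$, then $O$ consists of a common rooted subforest $S$ of the two patterns, and of a common initial part of the two arms at each shared hint that has an arm in both.

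\emph{Comparison of second moments.}
By Fact~\ref{fact:mecke}, $\E F^2$ is also a sum over common subforests $S$. It has the form
\[
\sum_S\E\Big[w_S\,\Big\langle g_S,\Big(\bigotimes_{h\text{ a hint of }S}\Gamma_h\Big)g_S\Big\rangle\Big].
\]
The weight $w_S\ge0$ and the tensor $g_S$ depend on the labels of the ordinary nodes of $S$. The tensor $g_S$ is obtained by summing over all patterns and all embeddings of $S$ into them, and integrating out the rest. For a hint $h$ at $v$, the matrix $\Gamma_h$ is the second moment of $(1,Y)$ given $\sigma_v$.

The overlaps with $c=2$ converge to the same expression, except that the block $\E[YY^\top\mid\sigma_v]$ of $\Gamma_h$ is replaced by
\[
\lambda^{-2}\sum_{j\ge0}\beta_1^j\,\E[\phi_{u_j}\phi_{u_j}^\top\mid\sigma_v].
\]
Here $j$ is the length of the common part of the arms, and $u_j$ is a descendant $j+1$ generations below $v$. This matrix is at least $\phi_v\phi_v^\top$, and by the choice of $\theta$ it is at most $\E[YY^\top\mid\sigma_v]$. So each $\Gamma_h$ is replaced by a smaller positive semidefinite matrix. Tensor products preserve this order, and therefore $\limsup\E f^2\le\E F^2$.

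It follows that $\limsup\E(f-x)^2\le\E(F-x)^2$. Averaging $f$ over the random splitting of $G$ gives a polynomial in $A$ of degree $O(\log n)$, whose error is no larger by Jensen's inequality.
\end{proof}

\section{Lower bounds against low-degree polynomials}\label{sec:lower}

\subsection{Unfolding a polynomial onto the tree}

We prove Theorem~\ref{thm:unfold}. Let $\rho=1/(1+\nu)$ and $\kappa=\nu/16$. For a pair $e=ij$ let $p_e=\frac dnW(\sigma_i,\sigma_j)\le\Lambda/n$. For a set $H$ of pairs write $p^H=\prod_{e\in H}p_e$, and define $A^H$ likewise. Since $A_e^2=A_e$, we may write $f=\sum_{|H|\le D}f_HA^H$. Put
\[
\hat f_B=\sum_{H\supseteq B}f_H\,p^{H\setminus B},\qquad N_B=\E\big[p^B\hat f_B^2\big].
\]
Then $f=\sum_B\hat f_B\prod_{e\in B}(A_e-p_e)$. Given the labels these terms are orthogonal, so
\begin{equation}\label{eq:parseval}
\E f^2\ge\sum_B(1-\Lambda/n)^{|B|}N_B .
\end{equation}

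For a set $T$ of pairs, let $V(T)$ consist of the \emph{roots} $1,\dots,m$ and the endpoints of the edges of $T$. Call $T$ a \emph{rooted forest} if it is a forest on $V(T)$ with exactly one root in each component. In this subsection $S$ and $T$ always denote rooted forests. Define the signed weights
\[
\chi(T,H)=\prod_{w\notin V(T)}\big(1-\#\{\text{edges of $H$ between $w$ and $V(T)$}\}\big).
\]
For $R\subseteq V(S)$, let $\cL(S,R)$ be the collection of edge sets $L$, disjoint from $S$, such that every edge of $L$ meets $R$ and $L$ covers $R$. We need two lemmas, whose proofs follow that of the theorem.

\begin{lemma}[Cancellation]\label{lem:cancel}
Let $S\subseteq H$, and let $L\subseteq H\setminus S$ consist of edges that meet $V(S)$. Then
\[
\sum_{T:\ S\subseteq T\subseteq H\setminus L}\chi(T,H)=\chi(S,L).
\]
In particular $\sum_{T\subseteq H}\chi(T,H)=1$.
\end{lemma}

The right-hand side vanishes if some vertex outside $V(S)$ meets exactly one edge of $L$. This is the reason why the next sum is small.

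\begin{lemma}[Counting]\label{lem:count}
Assume \eqref{eq:degree}. If $|S|\le D$ and $R\subseteq V(S)$, then
\[
\sum_{L\in\cL(S,R)}\chi(S,L)^2\Big(\frac{4\Lambda}{\kappa n}\Big)^{|L|}\le\eta^{|R|}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:unfold}]
We construct $F$ with $\E[xF]=\E[xf]$ and $\E F^2\le\E f^2$.

\emph{The estimator.}
The observer names the roots of the trees $1,\dots,m$, and gives every other node an independent uniform name from $[n]$. A \emph{copy} of $T$ maps each $v\in V(T)$ to a node named $v$, roots to roots and children to children. For a node, let $\zeta=1/\eta$ if its label is revealed and $\zeta=0$ otherwise.

Let $g$ be a function of the labels and the variables $\zeta$ on $V(T)$, and let $[T,g]$ be its sum over all copies of $T$. By Fact~\ref{fact:mecke}, $\E[T,g]=\E[(p/\rho)^Tg]$, where on the right the labels and the $\zeta$ are independent. The common nodes of a copy of $T$ and a copy of $T'$ form a copy of some $S\subseteq T\cap T'$. Applying Fact~\ref{fact:mecke} to $T$ and $T'$ glued along $S$ gives
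\begin{equation}\label{eq:glue}
\E\Big(\sum_T[T,g_T]\Big)^2=\sum_S\E\Big[(p/\rho)^S\Big(\sum_{T\supseteq S}\E_S\big[(p/\rho)^{T\setminus S}g_T\big]\Big)^2\Big],
\end{equation}
where $\E_S$ conditions on the labels and the $\zeta$ on $V(S)$.

For $T\subseteq H$, let $\partial(T,H)$ be the set of vertices of $V(T)$ that meet an edge of $H\setminus T$. Define $F=\sum_T[T,g_T]$, where
\[
g_T=\rho^{|T|}\sum_{H\supseteq T}f_H\,\chi(T,H)\,\E_T\big[p^{H\setminus T}\big]\prod_{v\in\partial(T,H)}\zeta_v .
\]
The factor $\E_T[p^{H\setminus T}]$ depends only on the labels in $\partial(T,H)$, and the product vanishes unless all of them are revealed. So the observer can compute $F$. Since $\E\zeta=1$, Lemma~\ref{lem:cancel} gives
\[
\E[xF]=\sum_Hf_H\,\E[xp^H]\sum_{T\subseteq H}\chi(T,H)=\E[xf].
\]

\emph{The second moment.}
By \eqref{eq:glue}, $\E F^2=\sum_S\rho^{|S|}\E[p^SQ_S^2]$, where $|S|\le D$ and
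\[
Q_S=\sum_{H\supseteq S}f_H\,\E_S\big[p^{H\setminus S}\big]\sum_{T:\ S\subseteq T\subseteq H}\chi(T,H)\prod_{v\in\partial(T,H)\cap V(S)}\zeta_v .
\]
Expand $Q_S=\sum_{R\subseteq V(S)}Q_{S,R}\prod_{v\in R}(\zeta_v-1)$. The variables $\zeta_v-1$ are independent and centered, with variance at most $1/\eta$. Therefore
\begin{equation}\label{eq:QSR}
\E F^2\le\sum_{S,R}\rho^{|S|}\eta^{-|R|}\,\E\big[p^SQ_{S,R}^2\big].
\end{equation}
The coefficient $Q_{S,R}$ is given by the formula for $Q_S$, with the last product replaced by the indicator that $H\setminus T$ covers $R$. By M\"obius inversion this indicator equals $\sum_{L\subseteq H\setminus T}\omega_R(L)$, where
\[
\omega_R(L)=\sum_{L'\subseteq L}(-1)^{|L\setminus L'|}\,\mathbf 1\{L'\text{ covers }R\}.
\]
We have $|\omega_R(L)|\le2^{|L|}$. Also $\omega_R(L)=0$ unless $L$ covers $R$ and every edge of $L$ meets $R$. Summing first over $T$ with Lemma~\ref{lem:cancel}, and then over $H\supseteq S\cup L$, we obtain the exact formula
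\[
Q_{S,R}=\sum_{L\in\cL(S,R)}\omega_R(L)\,\chi(S,L)\,\E_S\big[p^L\hat f_{S\cup L}\big].
\]
By Cauchy--Schwarz, $\E_S[p^L\hat f_{S\cup L}]^2\le(\Lambda/n)^{|L|}\E_S[p^L\hat f_{S\cup L}^2]$. A second application of Cauchy--Schwarz, with weights $\kappa^{|L|}$, and Lemma~\ref{lem:count} give
\[
Q_{S,R}^2\le\eta^{|R|}\sum_{L\in\cL(S,R)}\kappa^{|L|}\,\E_S\big[p^L\hat f_{S\cup L}^2\big].
\]
Insert this into \eqref{eq:QSR} and group the terms by $B=S\cup L$. The set $L$ determines $S$, and it covers at most $4^{|L|}$ sets $R$. Hence
\[
\E F^2\le\sum_BN_B\sum_{L\subseteq B}\rho^{|B|-|L|}(4\kappa)^{|L|}=\sum_B(\rho+4\kappa)^{|B|}N_B .
\]
Finally $\rho+4\kappa\le1-\nu/4\le1-\Lambda/n$ by \eqref{eq:degree}, and \eqref{eq:parseval} gives $\E F^2\le\E f^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cancel}]
Let every non-root vertex $w$ choose a pointer. It may point along any edge of $H$ at $w$, each with weight $1$, or nowhere, with weight $1-\deg_H(w)$. The weights at each vertex sum to $1$. A configuration has the product of the weights of its choices.

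The vertices whose pointers lead to a root span a rooted forest. This forest equals $T$ exactly when the non-root vertices of $V(T)$ point to their parents in $T$ and no other vertex points into $V(T)$. This event has weight $\chi(T,H)$. So the sum in the lemma is the weight of the event that the forest contains $S$ and avoids $L$.

The forest contains $S$ exactly when the non-root vertices of $V(S)$ point to their parents in $S$. Given this, an edge of $L$ with both ends in $V(S)$ is never used. An edge of $L$ with an end $w\notin V(S)$ is used exactly when $w$ points along it. So the event has weight $\chi(S,L)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $y=4\Lambda/(\kappa n)$, $u=\eta/e$, $N=D+m\ge|V(S)|$ and $z=|R|y/u$. Since $\Lambda/\kappa\ge1$ and $52\cdot16^2e^2<10^5$, condition \eqref{eq:degree} gives
\begin{equation}\label{eq:small}
\frac N{u^2}(y+3ny^2)\le\frac{52N\Lambda^2}{u^2\kappa^2n}\le1 .
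\end{equation}
In particular $z\le1$.

The edges of any $L\in\cL(S,R)$ have at least $|R|$ endpoints in $R$, counted with multiplicity. So the sum does not decrease if we multiply it by $u^{|R|}$ and give each such endpoint a factor $1/u$. Now extend the sum to all sets of edges that meet $R$, after which it factorizes. There are at most $|R|N$ such edges inside $V(S)$, and each gives a factor of at most $1+y/u^2$. Each vertex outside $V(S)$ gives the factor
\[
\sum_{j\ge0}\binom{|R|}j(1-j)^2\Big(\frac yu\Big)^j\le1+\sum_{j\ge2}\frac{z^j}{(j-2)!}\le1+3z^2 .
\]
Using $|R|\le N$ and \eqref{eq:small}, the sum is at most $u^{|R|}\exp(|R|Ny/u^2+3nz^2)\le(eu)^{|R|}=\eta^{|R|}$.
\end{proof}

\subsection{Lower bound for estimating communities}

We return to the mixed-membership model with constant parameters. For finitely many labels, statements like the following go back to work on robust reconstruction \cite{JM04,KMS16}. We include a proof that covers continuous labels and kernels with zeros.

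\begin{lemma}[The threshold on the tree]\label{lem:ks}
If $d\lambda^2<1$, then $q(d,\eta)\le C\eta$ for a constant $C$ and all $\eta>0$. If $d\lambda^2>1$, then $q(d,\eta)\ge\delta$ for all $\eta>0$.
\end{lemma}

\begin{proof}
Let $q_t$ be the accuracy from the observation up to depth $t$. Then $q_0=\eta$ and $q_t\to q(d,\eta)$. Suppose that the root is not revealed. Let $m_i$ be the posterior mean of $\phi$ at its $i$-th child, given that child's subtree of depth $t$. Use the reference measure under which there are $\mathrm{Poisson}(d)$ independent subtrees with their unconditional law. Under it, the $m_i$ are centered with covariance $q_tI$.

The likelihood of the root label $\phi$ is $L(\phi)=\prod_i(1+\lambda\ip{\phi,m_i})$. Put $Z=\E_\phi L(\phi)$ and $U=\E_\phi\phi L(\phi)$. The posterior mean is $U/Z$, and its expected squared norm is the reference expectation of $\|U\|^2/Z$. Under the reference measure, $\E Z=1$ and $\E L(\phi)L(\phi')=\exp(d\lambda^2q_t\ip{\phi,\phi'})$. Expanding the exponential gives
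\[
\E\|U\|^2=(k-1)d\lambda^2q_t+O(q_t^2),\qquad\E(Z-1)^2=O(q_t^2).
\]
We have $\|U\|^2\le KZ^2$. Distinguishing whether $Z\ge1/(1+a)$, we find for any $a>0$ that
\[
\|U\|^2/Z\le(1+a)\|U\|^2+K(1+1/a)^2(Z-1)^2 .
\]
Hence $q_{t+1}\le\eta+(1+a)d\lambda^2q_t+O_a(q_t^2)$. If $d\lambda^2<1$, choose $a$ with $(1+a)d\lambda^2<1$. Induction gives $q_t=O(\eta)$ for all small $\eta$, and for larger $\eta$ the bound is trivial.

If $d\lambda^2>1$, let $X=(d\lambda)^{-t}\sum_v\zeta_v\phi_v$, summed over the nodes at depth $t$. By Fact~\ref{fact:mecke}, $\E\ip{X,\phi_o}=k-1$ and $\E\|X\|^2=(k-1)(\sum_{j<t}\beta^j+\beta^t/\eta)$. Apply Cauchy--Schwarz and let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c) and Corollary~\ref{cor:ks}]
Apply Theorem~\ref{thm:unfold} with $m=2$, $x=\ip{\phi_1,\phi_2}$ and $\Lambda=1+d(1+K)$. On two independent trees, the posterior mean of $x$ is the inner product of the posterior means at the roots. By symmetry each of these has second moment $qI$, where $q=q((1+\nu)d,\eta)$. Hence
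\[
\MMSE_{\le D}\ge1-q\big((1+\nu)d,\eta\big)^2\qquad\text{whenever \eqref{eq:degree} holds.}
\]
For part (c), take $\nu=\eta/d$ and a sufficiently small constant $\eta$. For the corollary, fix $\nu\le1$ with $(1+\nu)d\lambda^2<1$, and take $\eta=(\Lambda/\nu)\sqrt{10^5(D+2)/n}$. If $\eta\le1$, apply Lemma~\ref{lem:ks}. If $\eta>1$, the claim is trivial for large $C$.
\end{proof}

\begin{remark}[Linear degree is the right order]\label{rem:linear}
The Bayes estimator $\E[\ip{\phi_1,\phi_2}\mid G]$ is a function of the edge set, bounded by $K$. By Fact~\ref{fact:mobius}, some polynomial of degree $D$ approximates it with mean squared error at most
\[
K^2\,\E\big[9^{|G|}\mathbf 1\{|G|>D\}\big]\le K^2e^{-D}\,\E(9e)^{|G|}\le e^{-D+O(n)} .
\]
So polynomials of degree $O(n)$ attain the information-theoretic optimum. The analogous fact for the spiked Wigner model is proved in \cite{FJSW26}.
\end{remark}

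\appendix
\section{Toolkit}

\begin{fact}[Dirichlet moments]\label{fact:dir}
Let $\tilde e_s=e_s-\frac1k\one$. Then $\|\phi\|^2\le K$, $\E\phi=0$, $\E\phi\phi^\top=I$, and
\[
\E\phi^{\otimes3}=\frac{2\sqrt K}{\alpha+2}\sum_s\tilde e_s^{\otimes3}.
\]
Every tensor in $\HH^{\otimes j}$ that is invariant under permuting the $k$ communities is a linear combination of the tensors $\bigotimes_{B\in\cP}\E\phi^{\otimes B}$, where $\cP$ ranges over the partitions of $[j]$.
\end{fact}

\begin{proof}
The norm bound is immediate. Write $z^{(j)}=z(z+1)\cdots(z+j-1)=\sum_\cP\prod_{B\in\cP}(|B|-1)!\,z$. For $\alpha>0$, the standard formula $\E\prod_s\sigma(s)^{j_s}=\prod_s(\alpha/k)^{(j_s)}/\alpha^{(j)}$, with $j=\sum_sj_s$, says that
\[
\E\sigma^{\otimes j}=\frac1{\alpha^{(j)}}\sum_\cP\bigotimes_{B\in\cP}\Big(\frac{\alpha(|B|-1)!}k\sum_se_s^{\otimes B}\Big).
\]
The case $\alpha=0$ is the limit. Projecting to $\HH$ replaces $e_s$ by $\tilde e_s$ and removes the partitions with a singleton, which gives the stated moments. The invariant tensors are spanned by the products $\bigotimes_{B\in\cP}\sum_s\tilde e_s^{\otimes B}$. In the formula above, the partition with one block has a nonzero coefficient, so the last claim follows by induction on $j$.
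\end{proof}

\begin{fact}[Sums over subtrees]\label{fact:mecke}
Let $T$ be a finite forest with $m$ roots, and let $g$ be a bounded function of labels on $V(T)$. Sum over all injective maps $\iota$ from $T$ into $m$ independent copies of $\cT(d,\eta)$ that preserve the roots and the parent relation. Then
\[
\E\sum_\iota g(\sigma\circ\iota)=\E_{\sigma\sim\mu^{V(T)}}\Big[g(\sigma)\prod_{uv\in T}d\,W(\sigma_u,\sigma_v)\Big].
\]
The same holds if $g$ is also multiplied by an integrable function of the root labels. Independent marks, such as names and the variables $\zeta$, may be included in the labels, and hints may be treated as a second type of child.
\end{fact}

This is the multivariate Mecke formula \cite[Chapter~4]{LP17}, applied one generation at a time.

\begin{fact}[Truncation]\label{fact:mobius}
Let $F$ be a function on the down-sets of a finite partially ordered set $\mathcal B$, with $|F|\le1$. Put $\hat F(T)=\sum_L(-1)^{|L|}F(T\setminus L)$, summed over the sets $L$ of maximal elements of $T$. Then $F(\mathcal B)=\sum_T\hat F(T)$. Dropping the terms with $|T|>N$ changes this sum by at most $3^{|\mathcal B|}\mathbf 1\{|\mathcal B|>N\}$.
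\end{fact}

\begin{proof}
The coefficient of $F(T')$ in the sum is $\sum_L(-1)^{|L|}$, where $L$ ranges over the sets of minimal elements of $\mathcal B\setminus T'$. It vanishes unless $T'=\mathcal B$. The bound follows from $|\hat F(T)|\le2^{|T|}$.
\end{proof}

We use this fact for edge sets with the trivial order, and for the non-root nodes of a forest ordered by ancestry.

\end{document}
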